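# Invariance of white noise for the Benjamin–Ono equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the periodic Benjamin–Ono equation with white noise initial data of arbitrary variance. After a deterministic, logarithmically divergent translation, the solutions with regularized data converge almost surely, locally uniformly in time. The limiting flow preserves white noise. The Gérard–Kappeler Birkhoff map extends to an isomorphism of probability spaces that sends white noise to a sequence of independent Gaussians. This solves the white noise problem posed by Tzvetkov.

## 1. Introduction

We consider real, mean-zero solutions of
$$\partial_tu=\partial_x(|D|u-u^2),\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\quad D=-i\partial_x. \tag{BO}$$

### Previous results

Molinet [M] proved global well-posedness in $L^2$, using Tao's gauge transform [Ta]. Gérard and Kappeler [GK] constructed global Birkhoff coordinates $\Phi(u)=(\zeta_n(u))_{n\ge1}$. Gérard, Kappeler and Topalov [GKT1] proved well-posedness in $H^s$ for $s>-1/2$ and ill-posedness in $H^{-1/2}$; see also Killip, Laurens and Vişan [KLV]. Gérard and Topalov [GT] reached the endpoint space $H^{-1/2,\sqrt{\log}}\subset H^{-1/2}$.

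Invariance of the measures attached to the energy and the higher conservation laws is due to Deng, Tzvetkov and Visciglia [D, TV, DTV]. Tzvetkov [Tz] constructed nondegenerate invariant measures on every $H^s$, $s>-1/2$.

The measure attached to the conserved $L^2$ norm is white noise. It gives $H^{-1/2}$ measure zero, so none of these results defines its evolution. Tzvetkov [Tz, §§1, 4] constructed a renormalized flow on random sequences $(\zeta_n)$. He posed the "challenging open problem" of extending the Birkhoff map to that setting, in particular so as to solve (BO) with white noise data. For KdV, invariance of white noise is known [QV, O, KMV]. For cubic NLS, see the recent preprint [X], which is not used here.

### The result

Fix $\sigma>0$. Let $\xi=\sum_{n\ne0}\xi_ne^{inx}$, where $\xi_{-n}=\bar\xi_n$ and $(\xi_n)_{n\ge1}$ are independent circular complex Gaussians with $\mathbb E|\xi_n|^2=\sigma^2$. Its law $\rho$ is white noise. Let $\nu$ be the law on $\mathbb C^{\mathbb N}$ of independent circular Gaussians with $\mathbb E|\zeta_n|^2=\sigma^2/n$. Tzvetkov's flow is defined $\nu$-almost everywhere by
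$$(\Theta_t\zeta)_n=e^{it\Omega_n}\zeta_n,\qquad \Omega_n=n^2+2\sum_{k<n}(n-k)|\zeta_k|^2-2n\sum_{k\ge1}\Big(|\zeta_k|^2-\frac{\sigma^2}k\Big).$$

Let $\chi:\mathbb R\to[0,1]$ be even, compactly supported, of bounded variation, and equal to $1$ near $0$. The sharp cutoff $1_{[-1,1]}$ is allowed. Put
$$\xi^N=\chi(D/N)\xi,\qquad s_r=\sigma^2\chi(r/N)^2,\qquad c_N=\sum_{r\ge1}\frac{s_r}r=\sigma^2\log N+O(1).$$
Let $u_N$ be the smooth solution of (BO) with data $\xi^N$, and let $v_N(t,x)=u_N(t,x+2c_Nt)$.

**Theorem 1.**

(a) *Almost surely, $v_N$ converges in $C([-T,T];H^{-s})$ for all $T>0$ and $s>1/2$. The limit $U_t\xi$ does not depend on $\chi$, and $U_0\xi=\xi$.*

(b) *For every $t$, $U_t\xi$ has law $\rho$. For every $t'$, almost surely $U_tU_{t'}\xi=U_{t+t'}\xi$ for all $t$.*

(c) *Almost surely, $\Phi(\xi^N)$ converges coordinatewise to a limit $\Phi_\infty(\xi)$. The map $\Phi_\infty$ is an isomorphism, modulo null sets, from $\rho$ to $\nu$. It conjugates $U_t$ to $\Theta_t$.*

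(d) *The translation is necessary: almost surely $u_N\to0$ in $\mathcal D'(\mathbb R\times\mathbb T)$.*

Solutions are understood as limits of the approximations above. We make no claim about other approximation schemes, or about the data rougher than white noise that are also discussed in [Tz].

We also obtain the exact law of the spectrum of the Lax operator $L_u$, defined in §2.

**Corollary 2.** *Almost surely, $L_{\xi^N}+c_N$ converges in the norm resolvent sense to a self-adjoint operator with eigenvalues $\lambda_0^*<\lambda_1^*<\cdots$. The gaps $\lambda_n^*-\lambda_{n-1}^*-1$ are independent exponential variables with means $\sigma^2/n$. The variable $-\lambda_0^*/\sigma^2$ has the centered standard Gumbel law.*

### Method

Our approach resembles that of Genovese, Lucà and Valeri [GLV] for the derivative NLS: choose a gauge that simplifies the *conserved quantities* rather than the equation. Then, as in [TV], show at time zero that the truncation errors $\int P_{>N}(\cdot)P_{>N}(\cdot)$ vanish in Gaussian mean.

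Here we gauge the Lax operator, which generates all the conserved quantities. It becomes a diagonal operator, plus the divergent constant $-c_N$, plus a subcritical perturbation (§§3–4). The vanishing of the truncation errors gives a Gaussian integration by parts identity for the Birkhoff coordinates (§5). A deterministic argument then inverts the Birkhoff map below $H^{-1/2}$ (§6).

Our gauge operator is the adjoint of Tao's. Its link with the Birkhoff map for regular potentials appears in [GKT2]. Renormalization by an exponential transform is in the spirit of [HL]. The identity in §5 is a form of Stein's identity, or of the classical KMS condition [AS].

## 2. Preliminaries

Write $z=e^{ix}$ and $\langle n\rangle=1+|n|$. Integrals over $\mathbb T$ are normalized, $\langle f|h\rangle=\int f\bar h$, and $\|\cdot\|$ is the $L^2$ or operator norm. The space of real mean-zero $L^2$ functions is $L_0^2$.

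The operator $P_N$ projects onto frequencies $|n|\le N$, and $\Pi$ projects onto $n\ge0$. We put $P_{>N}=1-P_N$ and $\Pi_-=1-\Pi$. On $L^2_+=\Pi L^2$, let $T_af=\Pi(af)$, $Sf=zf$ and $L_u=D-T_u$.

We use the following results of [GK], valid for $u\in L_0^2$.

**(G1)** $L_u$ is self-adjoint with domain $H^1_+=\Pi H^1$ and has compact resolvent. Its eigenvalues $(\lambda_n)_{n\ge0}$ satisfy
$$\gamma_n:=\lambda_n-\lambda_{n-1}-1\ge0,\qquad \lambda_n=n-\sum_{k>n}\gamma_k.$$
There is a unique orthonormal eigenbasis with $\langle1|f_0\rangle>0$ and $\sqrt{\mu_n}:=\langle f_n|Sf_{n-1}\rangle>0$. Both $\lambda_n$ and $f_n$ are real analytic in $u$.

**(G2)** With $\zeta_0:=1$, one has $\langle1|f_n\rangle=\sqrt{\kappa_n}\,\zeta_n$, and $|\zeta_n|^2=\gamma_n$ for $n\ge1$. Here
$$\kappa_0=\prod_{p\ge1}\Big(1-\frac{\gamma_p}{\lambda_p-\lambda_0}\Big),\qquad \kappa_n=\frac1{\lambda_n-\lambda_0}\prod_{p\ge1,\,p\ne n}\Big(1-\frac{\gamma_p}{\lambda_p-\lambda_n}\Big).$$

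**(G3)** $\Phi$ is a homeomorphism from $L_0^2$ onto $h^{1/2}=\{\zeta:\sum n|\zeta_n|^2<\infty\}$. Each $\zeta_n$ is real analytic, with gradient in $H^1$. For the bracket $\{F,F'\}=\int(\partial_x\nabla F)\nabla F'$,
$$\{\zeta_n,\bar\zeta_k\}=-i\delta_{nk},\qquad\{\zeta_n,\zeta_k\}=0.$$

**(G4)** Under (BO), $\zeta_n(t)=e^{it\omega_n}\zeta_n(0)$, where
$$\omega_n=n^2-2\sum_k\min(n,k)\gamma_k=n+2\sum_{0\le j<n}\lambda_j.$$

**(G5)** $L_uS=SL_u+S-\langle S\,\cdot\,|u\rangle1$. If $\gamma_{n+1}=0$, then $\langle Sf_n|u\rangle=0$.

The normalization in (G1) gives
$$\zeta_n(u(\cdot+y))=e^{iny}\zeta_n(u). \tag{1}$$

Let $M_{np}=\langle f_p|Sf_n\rangle$ be the matrix of the contraction $S^*$. By (G5),
$$(\lambda_p-\lambda_n-1)M_{np}=-\langle f_p|1\rangle\langle u|Sf_n\rangle.$$
Comparing with the case $p=n+1$ gives
$$M_{n,n+1}=\sqrt{\mu_{n+1}},\qquad M_{np}=\sqrt{\frac{\mu_{n+1}\kappa_p}{\kappa_{n+1}}}\,\frac{\zeta_{n+1}\bar\zeta_p}{\lambda_p-\lambda_n-1}\quad(p\ne n+1). \tag{2}$$
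Here $|\lambda_p-\lambda_n-1|\ge|p-n-1|$. Each row of $M$ has norm one, and $\sum_p\kappa_p|\zeta_p|^2=1$. Hence
$$\frac1{\mu_{n+1}}=1+\frac{\gamma_{n+1}}{\kappa_{n+1}}\sum_{p\ne n+1}\frac{\kappa_p|\zeta_p|^2}{(\lambda_p-\lambda_n-1)^2}\le1+\frac{\gamma_{n+1}}{\kappa_{n+1}}. \tag{3}$$

**Convention.** Fix $0<\varepsilon\le10^{-3}$. Given a parameter $A\ge1$, both $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CA^CY$. The constant $C$ is deterministic and independent of $N$. The polynomial dependence on $A$ is needed in §5.

**Lemma 3.** *Suppose $\gamma_n\le An^{-a}$ for all $n\ge1$, where $0<a<1$. Then $\langle n\rangle^{-1}\lesssim\kappa_n\lesssim\langle n\rangle^{-1}$. For $n\ge1$,*
$$n\kappa_n=1+O(n^{-a}\log 2n).$$

*Proof.* We have $\lambda_n-\lambda_0=n+O(n^{1-a})$ and $\sum_{p\ne n}\gamma_p/|p-n|\lesssim n^{-a}\log2n$. This proves the lemma for $n\ge n_0=CA^C$. It remains to show $1\lesssim\kappa_n\le1$ for $n<n_0$.

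Write the factors in (G2) as $(\lambda_{p-1}+1-\lambda_n)/(\lambda_p-\lambda_n)$. By telescoping, when $n\ge1$ their product over $p<n$ lies in $[1,\lambda_n-\lambda_0]$. Their product over $n<p\le P$ lies in $[(\lambda_P-\lambda_n)^{-1},1]$. For a suitable $P\lesssim1$, the product over $p>P$ lies in $[1/2,1]$. ∎

## 3. The gauged Lax operator

In §§3–5 we write $u=\xi^N$, $c=c_N$ and $\mathcal L=L_u+c$. Define
$$b=\sum_{r\ge1}\frac{\hat u(r)}rz^r,\qquad g=e^{b-\bar b},\qquad G=T_g=T_{e^{-\bar b}}T_{e^b}.$$
Then $|g|=1$, $Dg=ug$ and $G^{-1}=T_{e^{-b}}T_{e^{\bar b}}$. Moreover,
$$L_uGz^n=nGz^n+\Pi\big(u\,\Pi_-(gz^n)\big). \tag{4}$$
Define $V$ by
$$G^{-1}\mathcal LG=\Delta+V,\qquad \Delta z^n=d_nz^n,\qquad d_n=n+\ell_n,\qquad\ell_n=\sum_{1\le r\le n}\frac{s_r}r.$$
For fixed $N$, the operator $V$ is bounded on $L_+^2$. Set
$$V_{mn}=\langle Vz^n|z^m\rangle,\qquad a_n=\widehat{\bar g}(n),\qquad w_n=\widehat{u\bar g}(n)=-na_n.$$

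**Proposition 4.** *There is a random variable $A\ge1$, with all moments finite, such that almost surely, for all $N$,*
$$\|g\|_{C^{2/5}}+\|G^{-1}\|\le A,\qquad|\hat u(n)|+|w_n|\le A\langle n\rangle^\varepsilon,\qquad\|u\|_{L^\infty}\le AN^{1/2+\varepsilon}, \tag{5}$$
$$|V_{mn}|\le A\langle m\rangle^\varepsilon\langle n\rangle^{-1/2+\varepsilon}, \tag{6}$$
$$\sup_{\theta\in\mathbb R}\Big|\sum_{n\in I}e^{in\theta}w_{n+k}\bar w_n\Big|\le AR^{3/4+\varepsilon}. \tag{7}$$
*In (7), $R\ge1$ is an integer, $I\subset[R,2R]$ is an interval, and $1\le k\le R^{1/10}$.*

*Almost surely, as $N\to\infty$, $G^{\pm1}$ converge in operator norm and $V$ converges in the weighted supremum norm of (6). The limits do not depend on $\chi$.*

*Proof.* **Step 0: Gaussian tools.** For $0<\alpha<1/2$, $\eta<1/2-\alpha$ and $N'\ge N$, Gaussian moment bounds and Sobolev embedding give
$$\|b^N-b^{N'}\|_{L^p(\mathbb P;C^\alpha)}\le C_pN^{-\eta}. \tag{8}$$
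By Borel–Cantelli, $b^N$ converges almost surely in $C^\alpha$.

Let $\alpha<1/2$ be close to $1/2$. The letter $K$ denotes any quantity of the form $C\exp(C\sup_N\|b^N\|_{C^\alpha})$. By Fernique's theorem it has all moments. This proves the assertions about $g$ and $G^{\pm1}$. Bernstein's inequality gives the bound for $\|u\|_{L^\infty}$. Jackson's theorem and the $L^4$ boundedness of $\Pi$ give
$$\|\Pi_-(z^jg)\|_{L^4}+\|\Pi(z^{-j}g)\|_{L^4}\le K\langle\max(j,0)\rangle^{-\alpha}. \tag{9}$$

For $r\ne0$, let $\partial_r$ be the Wirtinger derivative in $\hat u(r)$. Thus $\partial_rg=z^rg/r$ and $\partial_r\bar g=-z^r\bar g/r$. For a smooth $L^2(\mathbb T)$-valued function $Y$ of $u$, write
$$\int uY=\mathcal I(Y)+\sum_{r\ne0}s_r\int z^r\partial_{-r}Y. \tag{10}$$
We call the last sum the trace term. The term $\mathcal I(Y)$ is the Skorokhod integral of $\chi(D/N)Y$ against $\xi$. Meyer's inequality [N, Proposition 1.5.4] gives, for $1<p<\infty$,
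$$\|\mathcal I(Y)\|_{L^p(\mathbb P)}\le C_p\Big\|\Big(\|Y\|^2+\sum_r\|\partial_rY\|^2\Big)^{1/2}\Big\|_{L^p(\mathbb P)}. \tag{11}$$

**Step 1: the matrix $V$.** Put
$$p_m=(G^{-1})^*z^m=e^b\,\Pi(e^{-\bar b}z^m),\qquad Y=\Pi_-(gz^n)\,\bar p_m.$$
By (4), $V_{mn}=\int uY+(c-\ell_n)\delta_{mn}$. We have $\|p_m\|_{L^4}\le K$ and $\|\partial_r\bar p_m\|_{L^4}\le K/|r|$. Therefore (9) gives
$$\|Y\|\le K\langle n\rangle^{-\alpha},\qquad\|\partial_rY\|\le\frac K{|r|}\Big(\langle n\rangle^{-\alpha}+\langle\max(n+r,0)\rangle^{-\alpha}\Big).$$
By (11), $\|\mathcal I(Y)\|_{L^p(\mathbb P)}\le C_p\langle n\rangle^{-\alpha}$.

Since $Y$ has only negative frequencies, only $r\ge1$ contributes to the trace term. For such $r$, the factor $\overline{\Pi(e^{-\bar b}z^m)}$ is annihilated by $\partial_{-r}$. So $\partial_{-r}\bar p_m=z^{-r}\bar p_m/r$, and
$$z^r\partial_{-r}Y=\frac1r\big[z^r\Pi(gz^{n-r})-\Pi(gz^n)\big]\bar p_m.$$
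Now $\langle\Pi(gz^n)|p_m\rangle=\langle gz^n|p_m\rangle=\delta_{mn}$. The second term in the bracket therefore cancels the divergent term $c\,\delta_{mn}$ exactly. We obtain
$$V_{mn}=\mathcal I(Y)-\sum_{1\le r\le n}\frac{s_r}r\langle z^r\Pi_-(gz^{n-r})|p_m\rangle+\sum_{r>n}\frac{s_r}r\langle z^r\Pi(gz^{n-r})|p_m\rangle. \tag{12}$$
By (9), each inner product is at most $K\langle n-r\rangle^{-\alpha}$ in modulus. Hence
$$\|V_{mn}\|_{L^p(\mathbb P)}\le C_p\langle n\rangle^{-\alpha}\log(2+n).$$

**Step 2: the coefficients $w_n$.** Apply (10) to $Y=z^{-n}\bar g$. The trace term is $a_n\sum_{r\ne0}s_r/r=0$, so $\|w_n\|_{L^p(\mathbb P)}\le C_p$.

For $n\ge2J\ge2$, put
$$e_{n,J}=w_n-\sum_{|l|\le J}a_l\hat u(n-l)=\int u\,z^{-n}P_{>J}\bar g.$$
For $Y=z^{-n}P_{>J}\bar g$, the right side of (11) is at most $C_pJ^{-\alpha}$, as one sees by separating $|r|\le J/2$ from $|r|>J/2$. The trace term is $-a_n\sum_{|r-n|\le J}s_r/r$, which is bounded by $KJ^{-\alpha}$. Thus $\|e_{n,J}\|_{L^p(\mathbb P)}\le C_pJ^{-\alpha}$.

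Finally, for an interval $I\subset[1,3R]$ and $|j|\le R$, put
$$q_{R,I,j}=\sup_\theta\Big|\sum_{n\in I}e^{in\theta}\big(\hat u(n+j)\overline{\hat u(n)}-s_n\delta_{j0}\big)\Big|.$$
For fixed $\theta$, the sum is in the second Wiener chaos and has variance at most $CR$. Hypercontractivity, and Bernstein's inequality in $\theta$, give $\|q_{R,I,j}\|_{L^p(\mathbb P)}\le C_pR^{1/2+1/p}$.

**Step 3: uniformity in $N$.** Let $X_i^N$ be any of
$$\langle n\rangle^{1/2}V_{mn},\qquad \hat u(n),\qquad w_n,\qquad J^{1/2}e_{n,J},\qquad R^{-1/2}q_{R,I,j},$$
where $i$ is the tuple of integer parameters. We have shown that $\|X_i^N\|_{L^p(\mathbb P)}\le C_{p,\eta}\langle i\rangle^\eta$ for all $p<\infty$ and $\eta>0$. We claim that also
$$\|X_i^N-X_i^{N'}\|_{L^p(\mathbb P)}\le C_p\langle i\rangle^3N^{-1/5}\qquad(N'\ge N), \tag{13}$$
even when a different cutoff is used at level $N'$.

The two cutoffs agree on frequencies $|r|\le c_0N$, for some $c_0>0$. For the last four families, (13) follows from this fact, (8), and $w_n=-na_n$.

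For $V_{mn}$ we use (12). The space $C^{1/4}$ is an algebra on which $\Pi$ is bounded. So the function $Y$ of Step 1 satisfies
$$\|Y\|_{C^{1/4}}+|r|^{3/4}\|\partial_rY\|_{C^{1/4}}\le K\langle m\rangle^{1/4}\langle n\rangle^{1/4}.$$
The same bound holds for differences between levels $N$ and $N'$, with an extra factor $\|b^N-b^{N'}\|_{C^{1/4}}$. Apply Meyer's inequality to the difference of the two integrands $\chi(D/N)Y$, using $\partial/\partial\xi_r=\chi(r/N)\partial_r$. Changing $b$ contributes a factor $N^{-1/5}$, and changing either occurrence of the cutoff contributes $N^{-1/4}$.

In the sums in (12), the terms with $r\le c_0N$ change in total by at most $K\log(2N)\|b^N-b^{N'}\|_{L^\infty}$. The terms with $r>c_0N$ total at most $K\langle n\rangle^{1/4}N^{-1/4}$. This proves (13).

By (13), each $X_i^N$ converges almost surely to a limit $X_i^\infty$ that does not depend on $\chi$. Take $N_0=\lceil\langle i\rangle^{30}\rceil$ and $p\ge10$. Summing $p$-th moments gives
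$$\Big\|\sup_{N>N_0}|X_i^N-X_i^\infty|\Big\|_{L^p(\mathbb P)}\le C_p,\qquad\Big\|\sup_{N\le N_0}|X_i^N|\Big\|_{L^p(\mathbb P)}\le C_{p,\eta}N_0^{1/p}\langle i\rangle^\eta.$$
Now take $p$ large and sum over $i$. We find that $\sup_{i,N}\langle i\rangle^{-\eta}|X_i^N|$ has all moments, for every $\eta>0$. This proves (5) and (6). Entrywise convergence, together with (6) for $\varepsilon/2$, gives the convergence of $V$.

**Step 4: proof of (7).** We may assume $R\ge16$. Take $J=\lfloor\sqrt R\rfloor$, so that $k\le J/2$. In this step we suppress arbitrarily small powers of $R$ and random factors with all moments.

Replacing each $w_n$ by $w_n-e_{n,J}$ changes the sum by at most $RJ^{-1/2}$. The new sum is
$$\sum_{|l|,|l'|\le J}a_l\bar a_{l'}\sum_{n\in I}e^{in\theta}\hat u(n+k-l)\overline{\hat u(n-l')}.$$
Since $|a_l|$ is bounded by $\langle l\rangle^{-1}$, replacing the inner sums by their expectations costs $R^{1/2}$. Only the terms $l=l'+k$ remain. Since $\chi$ has bounded variation, replacing $s_{n-l'}$ by $s_n$ costs $J$. We are left with
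$$\Big(\sum_{n\in I}e^{in\theta}s_n\Big)\sum_{|l'|,|l'+k|\le J}a_{l'+k}\bar a_{l'}.$$
The unrestricted sum over $l'$ equals $\int|g|^2z^{-k}=0$. The restricted sum is therefore bounded by $J^{-1}$. The total is at most $R^{3/4}$, up to the suppressed factors. ∎

## 4. Birkhoff coordinates of regularized white noise

We work on the event of Proposition 4. Put $\lambda_n^*=\lambda_n+c$ and $\|\psi\|_{\mathcal L}=\|\psi\|+\|\mathcal L\psi\|$.

**Proposition 5.** *Uniformly in $N$, for $n\ge0$ and $\psi\in H_+^1$,*
$$|\lambda_n^*-d_n|\lesssim\langle n\rangle^{-2/5},\qquad\|f_n\|_{H^{1/3}}\lesssim\langle n\rangle^{1/3},\qquad\|\psi\|_{H^{1/3}}\lesssim\|\psi\|_{\mathcal L}. \tag{14}$$
*There are real numbers $\theta_n$ such that, for $n\ge1$,*
$$\sqrt n\,\zeta_n=-e^{-i\theta_n}w_n+O(n^{-1/4}),\qquad|e^{i\theta_{n+1}}-e^{i\theta_n}|\lesssim n^{-2/5}. \tag{15}$$
*As $N\to\infty$, $\mathcal L$ converges in the norm resolvent sense, and each $\lambda_n^*$ and $\zeta_n$ converges. The limits do not depend on $\chi$, and they satisfy*
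$$\lambda_0^*=-\sum_{k\ge1}\big(|\zeta_k|^2-\sigma^2/k\big). \tag{16}$$

*Proof.* Put $\beta=1/2-\varepsilon$. Let $\mathcal X$ be the Banach space of series $h=\sum_{n\ge0}h_nz^n$ with norm $|h|_*=\sum\langle n\rangle^{-\beta}|h_n|$. It contains $H^1_+$, and (6) gives
$$|(Vh)_m|\le A\langle m\rangle^\varepsilon|h|_*.$$

**Eigenvalues.** Suppose $(\Delta+\tau V)h=\lambda h$, with $0\ne h\in H^1_+$, $\tau\in[0,1]$ and $\lambda\in\mathbb C$. Let $d_j$ be a diagonal entry closest to $\lambda$. Since $1\le d_{m+1}-d_m\le1+\sigma^2$, we have $|d_m-\lambda|\ge|m-j|/2$. Splitting into $m\ll|\lambda|$, $m\sim|\lambda|$ and $m\gg|\lambda|$ gives
$$\sum_{m\ne j}\frac{\langle m\rangle^{\varepsilon-\beta}}{|d_m-\lambda|}\le C\langle\lambda\rangle^{-2/5}.$$
Let $|\lambda|\ge\Lambda:=CA^C$, with $C$ large. The eigenvalue equation then yields $|h|_*\le2\langle j\rangle^{-\beta}|h_j|$. Normalizing $h_j=1$, we get
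$$|\lambda-d_j|\le2A\langle j\rangle^{\varepsilon-\beta},\qquad|h_m|\le\frac{4A\langle m\rangle^\varepsilon\langle j\rangle^{-\beta}}{|m-j|}\quad(m\ne j). \tag{17}$$
In particular $d_j\ge\Lambda-2A$, and hence $|\lambda-d_j|<1/4$.

It follows that $\lambda_0^*>-\Lambda$. Also, for $n\ge\Lambda$, the circle $|\lambda|=d_n+1/2$ avoids the spectrum for every $\tau\in[0,1]$. By continuity of the Riesz projection, it encloses exactly $n+1$ eigenvalues. Thus (17) holds with $\lambda=\lambda_n^*$ and $j=n$ whenever $n\ge\Lambda+1$. This proves the first bound in (14). For smaller $n$, that bound follows from monotonicity and $\lambda_0^*>-\Lambda$. Consequently $\gamma_n\lesssim n^{-2/5}$, and Lemma 3 applies.

**Resolvent.** The operator $\Gamma=(\Delta+\Lambda)^{-1}V$ has norm at most $1/2$ on $\mathcal X$. It maps $\mathcal X$ to $H^{1/3}$ with norm $O(1)$. The operator $(\Delta+\Lambda)^{-1}$ maps $L_+^2$ boundedly to both spaces. We have
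$$(\mathcal L+\Lambda)^{-1}=G\big[1-\Gamma(1+\Gamma)^{-1}\big](\Delta+\Lambda)^{-1}G^{-1}. \tag{18}$$
Multiplication by $g\in C^{2/5}$ is bounded on $H^{1/3}$. This proves the third bound in (14).

**Eigenfunctions.** For $n\lesssim1$, the remaining estimates are now immediate. For larger $n$, let $h$ be as in (17) with $j=n$. Then
$$\|h-z^n\|\lesssim n^{-2/5},\qquad\|h\|_{H^{1/3}}\lesssim n^{1/3},\qquad\|Gh-gz^n\|\lesssim n^{-2/5}.$$
Write $f_n=e^{i\theta_n}Gh/\|Gh\|$. The second bound in (14) follows. So does the second bound in (15), because
$$0<\langle f_{n+1}|Sf_n\rangle=e^{i(\theta_{n+1}-\theta_n)}+O(n^{-2/5}).$$
By (17) and $|a_m|\lesssim\langle m\rangle^{-1+\varepsilon}$,
$$\langle1|Gh\rangle=\sum_{m\ge0}a_m\bar h_m=-w_n/n+O(n^{-7/5}).$$
Lemma 3 gives $n\kappa_n=1+O(n^{-1/3})$. With (G2), this proves the first bound in (15).

**Convergence.** By Proposition 4 and dominated convergence, every factor in (18) converges in the relevant operator norm. The limit has the form $G(1+\Gamma)^{-1}(\Delta+\Lambda)^{-1}G^{-1}$, so it is injective. It is compact and self-adjoint, and hence is the resolvent of a self-adjoint operator.

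The eigenvalues $\lambda_n^*$ are bounded for fixed $n$ and are separated by at least $1$. So they converge, and so do their spectral projections. By Lemma 3 and (3), $\kappa_0$ and each $\mu_n$ stay bounded away from zero. The normalized eigenfunctions $f_n$ therefore converge, by induction on $n$. Each $\kappa_n$ converges to a positive limit by dominated convergence. Hence each $\zeta_n$ converges.

Finally, (14) says that
$$\lambda_0^*+\sum_{k\le n}(\gamma_k-s_k/k)=O(n^{-2/5}).$$
Letting $N\to\infty$ and then $n\to\infty$ gives (16). ∎

We denote the limit of $\Phi(\xi^N)$ by $\Phi_\infty(\xi)$.

For $B\ge1$, let $\mathcal K_B$ be the set of sequences such that
$$|\zeta_n|\le Bn^{-1/2+\varepsilon},\qquad\Big|\sum_{n\in I}\zeta_{n+k}\bar\zeta_n\Big|\le BR^{-1/10} \tag{19}$$
for all $n\ge1$ and all $R,I,k$ as in (7). It is compact and metrizable in the product topology. It is preserved by the truncations $\pi_m\zeta=(\zeta_1,\dots,\zeta_m,0,\dots)$.

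**Proposition 6.** *For every $T$ there is an almost surely finite $B$ such that $\Phi(v_N(t))\in\mathcal K_B$ for all $N$ and $|t|\le T$. Moreover $\Phi(v_N(t))\to\Theta_t\Phi_\infty(\xi)$ in $\mathcal K_B$, uniformly for $|t|\le T$.*

*Proof.* By (G4) and (1), $\zeta_n(v_N(t))=e^{it\omega_n^*}\zeta_n$, where
$$\omega_n^*=n+2\sum_{0\le j<n}\lambda_j^*=n^2+2\sum_{1\le k<n}(n-k)\gamma_k+2n\lambda_0^*.$$
By (16), $\omega_n^*\to\Omega_n(\Phi_\infty(\xi))$. This gives coordinatewise convergence, uniformly for $|t|\le T$. The first condition in (19) follows from (15) and (5).

For $n\in[R,2R]$ and $k\le R^{1/10}$, (14) and (15) give
$$\omega_{n+k}^*-\omega_n^*=2nk+k^2+2k\ell_n+O(kR^{-2/5}),\qquad\zeta_{n+k}\bar\zeta_n=\frac{w_{n+k}\bar w_n}n+O(kR^{-5/4+2\varepsilon}).$$
Allow constants to depend on $T$. The sum in (19) at time $t$ then equals
$$e^{itk^2}\sum_{n\in I}\frac{e^{2itk\ell_n}}n\,e^{2itkn}w_{n+k}\bar w_n+O(kR^{-1/4+2\varepsilon}).$$
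The weight $e^{2itk\ell_n}/n$ has supremum and total variation $O(k/R)$ on $I$. Summation by parts and (7) bound the whole expression by $O(kR^{-1/4+2\varepsilon})$, which is $O(R^{-1/10})$. ∎

## 5. The Birkhoff coordinates are independent Gaussians

In this section we use the sharp cutoff, so $u=P_N\xi$. Constants may depend on the index $n$ of the coordinate considered.

**Lemma 7.** *For fixed $n$,*
$$\|\nabla\zeta_n(u)\|\lesssim1,\qquad\|P_{>N}\nabla\zeta_n(u)\|_{H^{1/2}}\lesssim N^{-1/40}.$$

*Proof.* **Step 1: products.** For $\psi,\psi'\in H_+^1$, we have $D\psi=\mathcal L\psi+(u-c)\psi-\Pi_-(u\psi)$. Therefore
$$D(\psi\bar\psi')=\big[(\mathcal L\psi)\bar\psi'-\psi\overline{\mathcal L\psi'}\big]-\Pi_-(u\psi)\bar\psi'+\psi\,\overline{\Pi_-(u\psi')}. \tag{20}$$

We estimate $P_{>N}$ of the last two terms in $L^2$. Split $\psi$ and $\psi'$ at frequency $J=\lceil N^{1/3}\rceil$, and use $H^{1/4}\subset L^4$. Terms containing a high-frequency piece are bounded by
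$$C\|u\|_{L^\infty}J^{-1/12}\|\psi\|_{H^{1/3}}\|\psi'\|_{H^{1/3}}.$$
In the other terms, only the frequencies $N-2J<|r|\le N$ of $u$ contribute. By (5), that part of $u$ has supremum norm $O(JN^\varepsilon)$.

For the bracket in (20) we use $L^{4/3}\subset H^{-1/4}$. Since $\varepsilon-1/36\le-1/40$, we obtain
$$\|P_{>N}(\psi\bar\psi')\|_{H^{1/2}}\lesssim N^{-1/40}\|\psi\|_{H^{1/3}}\|\psi'\|_{H^{1/3}}+N^{-1/4}\big\|(\mathcal L\psi)\bar\psi'-\psi\overline{\mathcal L\psi'}\big\|_{L^{4/3}}.$$
The last term vanishes when $\psi=\psi'=f_p$.

Let $\varphi$ be a real mean-zero trigonometric polynomial. By (14),
$$\Big|\int\varphi|f_p|^2\Big|\lesssim\vartheta\langle p\rangle^{2/3},\qquad\Big|\int\varphi\,\psi\bar\psi'\Big|\lesssim\vartheta\|\psi\|_{\mathcal L}\|\psi'\|_{\mathcal L}. \tag{21}$$
Here we may always take $\vartheta=\|\varphi\|$. If $P_N\varphi=0$, the preceding estimate allows $\vartheta=N^{-1/40}\|\varphi\|_{H^{-1/2}}$. By duality it suffices to prove $|\dot\zeta_n|\lesssim\vartheta$, where the dot is the derivative in the direction $\varphi$.

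**Step 2: derivatives.** First-order perturbation theory gives
$$\dot\lambda_p=-\int\varphi|f_p|^2,\qquad\dot f_j=i\tau_jf_j+\mathcal R_jT_\varphi f_j,\quad\tau_j\in\mathbb R.$$
Here $\mathcal R_j$ equals $(L_u-\lambda_j)^{-1}$ on $f_j^\perp$ and vanishes on $f_j$.

For $j\le n$, the spectral gap and (14) give $\|\mathcal R_jy\|_{\mathcal L}\lesssim\|y\|$. By (21) and duality, $\|\mathcal R_jT_\varphi f_j\|\lesssim\vartheta$. Differentiating $\operatorname{Im}\langle1|f_0\rangle=0$ and $\operatorname{Im}\langle f_j|Sf_{j-1}\rangle=0$ gives
$$\sqrt{\kappa_0}\,|\tau_0|\lesssim\vartheta,\qquad\sqrt{\mu_j}\,|\tau_j-\tau_{j-1}|\lesssim\vartheta.$$
Lemma 3 and (3) now imply $\|\dot f_n\|\lesssim\vartheta$.

It remains to differentiate $\kappa_n$. Put $x_p=\lambda_p-\lambda_n$. The factors in (G2) are $(x_{p-1}+1)/x_p$, and their numerators and denominators have modulus at least one. Also
$$\prod_{n<p\le P}\frac{x_{p-1}+1}{x_p}=\frac1{x_P}\prod_{n<p<P}\Big(1+\frac1{x_p}\Big).$$
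We have $x_p\ge p-n$ for $p>n$, and $|\dot x_p|\le2\|\varphi\|_{L^\infty}$. So the logarithmic derivative of this product converges as $P\to\infty$, uniformly along the line $u+\mathbb R\varphi$. Hence
$$|\dot\kappa_n/\kappa_n|\le C_n\sum_p\langle p\rangle^{-2}|\dot\lambda_p|\lesssim\vartheta,$$
by (21). Since $\zeta_n=\langle1|f_n\rangle/\sqrt{\kappa_n}$, the lemma follows. ∎

**Proposition 8.** *$\Phi_\infty(\xi)$ has law $\nu$.*

*Proof.* Let $F\in C_c^\infty(\mathbb C^d)$ and $1\le n\le d$. Put $\tilde F=F(\zeta_1,\dots,\zeta_d)$.

On the finite-dimensional space $P_NL_0^2$, the law of $u$ has density proportional to $e^{-\|u\|^2/2\sigma^2}$. The real and imaginary parts of $X=\partial_xP_N\nabla\zeta_n$ are Hamiltonian vector fields on this space, so they are divergence free. By (1),
$$\int uX=-d\zeta_n[\partial_xu]=-in\zeta_n.$$
By (G3) and Lemma 7,
$$d\tilde F[X]=\{\zeta_n,\tilde F\}-\int(\partial_xP_{>N}\nabla\zeta_n)\,P_{>N}\nabla\tilde F=-i\,\partial_{\bar\zeta_n}F+O(N^{-1/20}).$$
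The implicit constant is $CA^C$, which is integrable. Lemma 7 also shows that $\tilde FX$ is integrable. We may therefore integrate by parts:
$$\mathbb E\,d\tilde F[X]=\sigma^{-2}\,\mathbb E\Big[\tilde F\int uX\Big].$$
Letting $N\to\infty$, we find that the law $\nu_d$ of the first $d$ coordinates of $\Phi_\infty(\xi)$ satisfies
$$\int\partial_{\bar\zeta_n}F\,d\nu_d=\frac n{\sigma^2}\int\zeta_nF\,d\nu_d\qquad(1\le n\le d).$$
Thus the real distribution $\exp\big(\sigma^{-2}\sum_{j\le d}j|\zeta_j|^2\big)\nu_d$ is annihilated by every $\partial_{\bar\zeta_n}$. By conjugation it is annihilated by every $\partial_{\zeta_n}$. It is therefore constant. ∎

## 6. Inverting the Birkhoff map below $H^{-1/2}$

This section is deterministic. Constants may depend on $B$ and $\varepsilon$.

**Lemma 9.** *For $u\in L_0^2$ and integers $k,J\ge1$,*
$$\hat u(k)=\sum_{n\ge0}(M^k)_{nn},\qquad\|P_Ju\|\le\sqrt{8J}\Big(\frac18+\sum_n\gamma_n\Big). \tag{22}$$

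*Proof.* Iterating (G5) gives
$$L_uS^k=S^kL_u+kS^k-\sum_{j=0}^{k-1}\langle S^{k-j}\cdot|u\rangle z^j.$$
Apply this to $f_n$ and pair with $f_n$:
$$k\langle S^kf_n|f_n\rangle=\sum_{j=0}^{k-1}\langle S^{k-j}f_n|u\rangle\langle z^j|f_n\rangle.$$
By Parseval's identity, the sum over $n$ converges absolutely to $k\langle z^k|u\rangle$. Conjugating gives the first formula.

For the second, assume $P_Ju\ne0$ and put $\varphi=P_Ju/(\sqrt{8J}\,\|P_Ju\|)$. Then $\|\varphi\|_{L^\infty}\le1/2$. By the Fejér–Riesz theorem, $1+\varphi=|f|^2$ for a polynomial $f$ of degree at most $J$ with no zeros in the closed disc. We have $\|f\|=1$ and
$$|\hat f(0)|^2=\exp\int\log(1+\varphi)\ge e^{-\|\varphi\|^2}\ge1-\|\varphi\|^2.$$
Therefore
$$-\sum_n\gamma_n=\lambda_0\le\langle L_uf|f\rangle\le J\|\varphi\|^2-\int u\varphi=\frac18-\frac{\|P_Ju\|}{\sqrt{8J}}.\qquad∎$$

**Proposition 10.** *Let $s>1/2+80\varepsilon$. The maps $\Phi^{-1}\circ\pi_m$ converge uniformly on $\mathcal K_B$ to a continuous map $\Psi:\mathcal K_B\to H^{-s}$. On $\mathcal K_B\cap h^{1/2}$, $\Psi=\Phi^{-1}$.*

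*Proof.* Let $\zeta\in\mathcal K_B\cap h^{1/2}$ and $u=\Phi^{-1}(\zeta)$.

**Step 1: the tail of the trace.** Lemma 3 and (2) give $n\kappa_n=1+O(n^{-1+3\varepsilon})$ and
$$|M_{np}|\lesssim\frac{\langle n\rangle^\varepsilon\langle p\rangle^{-1+\varepsilon}}{|p-n-1|}\qquad(p\ne n+1). \tag{23}$$
In particular,
$$1-\mu_{n+1}=\sum_{p\ne n+1}|M_{np}|^2\lesssim\langle n\rangle^{-2+4\varepsilon}.$$
Write $M=Z+E$, where $Z_{np}=\delta_{p,n+1}$. The $n$-th row and the $n$-th column of $E$ have $\ell^2$ norm $O(\langle n\rangle^{-1+2\varepsilon})$. Expand
$$M^k=Z^k+\sum_{i+j=k-1}Z^iEZ^j+\sum_{i+l+j=k-2}Z^iEM^lEZ^j.$$

Let $R\ge2k^{10}$ and $n\in[R,2R]$, and consider the $(n,n)$ entry. That of $Z^k$ is zero. Since $\|M\|\le1$, that of the last sum is $O(k^2R^{-2+4\varepsilon})$. For $i+j=k-1$, we have
$$\lambda_{n-j}-\lambda_{n+i}-1=-k\big(1+O(R^{-1+2\varepsilon})\big).$$
So (2) gives
$$(Z^iEZ^j)_{nn}=M_{n+i,n-j}=-\frac1k\zeta_{n-j+k}\bar\zeta_{n-j}+O(R^{-2+5\varepsilon}).$$

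Sum over $n\in[R,2R)$. Each shifted interval lies in $[R/2,2R]$ and splits into two intervals to which (19) applies. The errors total $O(k^2R^{-1+5\varepsilon})$. Summing over dyadic blocks, we obtain
$$\Big|\sum_{n\ge R}(M^k)_{nn}\Big|\lesssim R^{-1/10}\qquad(R\ge2k^{10}). \tag{24}$$

**Step 2: dependence on distant coordinates.** Suppose $\zeta'\in\mathcal K_B\cap h^{1/2}$ agrees with $\zeta$ up to index $4m$. Use primes for the associated objects.

The eigenvalue differences with indices at most $4m$ agree. So (G2) gives $\kappa_n'/\kappa_n=1+O(m^{-1+2\varepsilon})$ for $n\le2m$. For $n<m$, the terms $p>2m$ contribute $O(m^{-2+2\varepsilon})$ to (3). Hence $\mu_{n+1}'/\mu_{n+1}=1+O(m^{-1+2\varepsilon})$. By (2),
$$M_{np}'=M_{np}\big(1+O(m^{-1+2\varepsilon})\big)\qquad(n,p<m).$$

Let $Q$ project onto the indices below $m$. Since $\|QMQ\|_{HS}\le\sqrt m$, we get $\|Q(M-M')Q\|\lesssim m^{-1/2+2\varepsilon}$. By (23),
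$$\|(1-Q)MQ\|_{HS}^2\lesssim\sum_{p<m}\langle p\rangle^{-2+2\varepsilon}\frac{m^{2\varepsilon}}{m-p}\lesssim m^{-1+2\varepsilon}.$$
Telescoping gives $\|M^kQ-(QMQ)^k\|\le k\|(1-Q)MQ\|$. The same bounds hold for $M'$. Therefore
$$|(M^k)_{nn}-(M'^k)_{nn}|\lesssim km^{-1/2+2\varepsilon}\qquad(n<m).$$
Use this for $n<R=\lceil m^{1/4}\rceil$, and use (24) for $n\ge R$. By (22),
$$|\hat u(k)-\hat u'(k)|\lesssim m^{-1/40}\qquad(m\ge16k^{40}). \tag{25}$$

**Step 3: conclusion.** Take $m=16J^{40}$ and $\zeta'=\pi_{4m}\zeta$. By (25), and by (22) applied to $u'$,
$$\|P_Ju\|\lesssim\sqrt J\Big(1+\sum_{n\le4m}|\zeta_n|^2\Big)\lesssim J^{1/2+80\varepsilon}. \tag{26}$$

For arbitrary $\zeta\in\mathcal K_B$, apply (25) and (26) to its truncations. Each Fourier coefficient of $\Phi^{-1}(\pi_m\zeta)$ is Cauchy in $m$, uniformly in $\zeta$. The high-frequency tails are uniformly small in $H^{-s}$. This gives uniform convergence. Each map $\Phi^{-1}\circ\pi_m$ is continuous by (G3), so $\Psi$ is continuous. The last assertion also follows from (G3). ∎

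## 7. Proofs of the main results

Define $\Psi(\zeta)=\lim_m\Phi^{-1}(\pi_m\zeta)$ on the Borel set where the limit exists in $H^{-1}$. This agrees with Proposition 10 for all $B$ and $\varepsilon$. Set
$$U_t=\Psi\circ\Theta_t\circ\Phi_\infty.$$

**Theorem 1(a).** By Propositions 6 and 10, $v_N(t)=\Psi(\Phi(v_N(t)))$. The map $\Psi$ is uniformly continuous on the compact set $\mathcal K_B$. Hence $v_N\to U_\cdot\,\xi$ in $C([-T,T];H^{-s})$ for $s>1/2+80\varepsilon$. Let $\varepsilon\to0$ and $T\to\infty$ along sequences. Independence of $\chi$ follows from Proposition 5. Since $v_N(0)=\xi^N$, we also get
$$\Psi(\Phi_\infty(\xi))=\xi\quad\text{almost surely}. \tag{27}$$

**Theorem 1(b) and (c).** By Proposition 8, $\Phi_\infty$ sends $\rho$ to $\nu$. By (27), $\Psi$ sends $\nu$ to $\rho$, and $\Phi_\infty\circ\Psi$ is the identity $\nu$-almost everywhere. So $\Phi_\infty$ is an isomorphism with inverse $\Psi$.

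Under $\nu$, conditionally on the moduli $|\zeta_n|$, the phases are independent and uniform. The frequencies $\Omega_n$ depend only on the moduli. Thus $(\Theta_t)$ is a group preserving $\nu$, as observed in [Tz]. Conjugating by $\Phi_\infty$ gives the invariance of $\rho$ and the group law.

**Theorem 1(d).** We have $\hat u_N(t,k)=e^{-2ikc_Nt}\hat v_N(t,k)$ and $c_N\to\infty$. By (a) and the Riemann–Lebesgue lemma, each coefficient with $k\ne0$ tends weakly to zero in $t$. The mean is zero, and $u_N$ is bounded in $C([-T,T];H^{-1})$. The claim follows. ∎

**Corollary 2.** The convergence is part of Proposition 5. The gaps are $|\zeta_n|^2$, so Proposition 8 gives their law. By (16),
$$-\lambda_0^*/\sigma^2=\sum_{k\ge1}\frac{E_k-1}k,$$
where the $E_k$ are independent standard exponential variables. By Rényi's representation, $\sum_{k\le n}E_k/k$ has the law of $\max_{k\le n}E_k$. After centering, this maximum converges in law to the centered Gumbel distribution. ∎
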